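# Functional equations for regular prehomogeneous spaces, without conditions on the singular orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local functional equation for the zeta functions of every regular prehomogeneous vector space over every local field of characteristic 0. The group need not be reductive. The singular set need not be a hypersurface, and nothing is assumed about its orbits or their stabilizers. For spaces of parabolic type this covers gradings of any length and every connected subgroup having an open orbit. In the $p$-adic case the proof is global.

## Introduction

Is the Fourier transform of a complex power of relative invariants again a combination of such powers? On the open orbit of the dual space, equivariance shows that it is. The difficulty is to exclude an additional term supported on the singular set.

**1.** Over $\mathbb R$ and $\mathbb C$, differential operators remove this term. This is the theorem of M. Sato and Shintani [SS], extended to several variables by F. Sato [S1] when the singular set is a hypersurface.

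Over a $p$-adic field, the theorems of Igusa [Ig] and F. Sato [S2] rest instead on an analysis of the singular orbits. One needs a finiteness condition, and on each singular stabilizer some relative character must be non-trivial.

Muller [Mu] considers gradings $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$ and a class of "very special" parabolic subgroups acting on $\mathfrak g_1$. She checks these conditions case by case (her Theorem 2.1.1), deduces the functional equation (her Theorem 3.5.2), and computes its coefficients by descent. Later work still goes through conditions on singular stabilizers: see Harinck–Rubenthaler [HR] for short gradings, and W.-W. Li [Li] for integrals with matrix coefficients. These conditions fail for other parabolic subgroups (§5.1), and we know of no published $p$-adic theorem that dispenses with them.

**2.** We remove them entirely.

> **Theorem.** The zeta functions attached to the open orbits of a regular prehomogeneous vector space, over any local field of characteristic 0, satisfy the local functional equation. The same holds for the partial Fourier transform along a regular subspace.

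The precise statement is Theorem 1.2.1. It contains Muller's Theorem 3.5.2 and the $p$-adic theorems just quoted.

We place the local space inside a global one and remove the singular terms of Poisson's formula by a test function at an auxiliary place. The test function at the given place then remains arbitrary.

Proving a local Fourier identity in this way is an idea of Waldspurger [Wa], carried over to other representations by Kazhdan and Polishchuk [KP]. Our convergence proof uses Tamagawa numbers in the manner of H. Saito [Sai]; see also [FL]. The passage to a convex hull comes from [S1]. Two further devices are needed. One is a global field over which the local orbits can be separated. The other is a regularization which retains the rational orbits of infinite volume.

We compute the coefficients for sufficiently ramified characters, in every residual characteristic. We do not obtain closed formulas for all characters, as [Mu] does for her families.

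**3.** The paper is arranged as follows.

- Section 1 defines the zeta functions and states the result.
- Section 2 passes to a number field.
- Section 3 studies a regularized global integral.
- Section 4 proves the theorem.
- Section 5 treats spaces of parabolic type and the coefficients.

## 1. Zeta functions

### 1.1 Regular spaces

Let $F$ be a local field of characteristic 0 and $\psi$ a non-trivial additive character. Let $G$ be a connected linear algebraic $F$-group and $V=E\oplus W$ a sum of two $G$-modules. Put $V^*=E\oplus W^\vee$. The main case is $E=0$.

Our only assumptions are that $G$ has an open orbit $\Omega$ in $V$, and that $W$ is *regular*. This means that for some $F$-rational relative invariant $f_0$ the map
$$\sigma(e,w)=(e,\ d_w\log f_0)$$
is dominant.

The following facts are standard [S1], [Ki]. The map $\sigma$ is an equivariant isomorphism of $\Omega$ onto an open orbit $\Omega^*\subset V^*$. Indeed, some power $f_0^N$ descends to a function $h$ on $\Omega^*$, and differentiating $h\circ\sigma=f_0^N$ gives, by Euler's identity,
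$$d_y\log h\,(\sigma(e,w))=-Nw. \tag{1}$$
Thus $x$ and $\sigma(x)$ have the same stabilizer $H_x$.

Let $\chi:G\to T$ be the torus quotient whose geometric characters are those trivial on $H_x$. Choose an equivariant $F$-morphism $f:\Omega\to T$, and put $f^*=f\circ\sigma^{-1}$. Up to constants, the relative invariants are the composites of $f$ with characters of $T$. We normalize $f_0=\chi_0\circ f$.

Let $\Delta\in F[V]$ be a reduced equation of the codimension one part of $V-\Omega$. Its absolutely irreducible factors give a basis of the character group $X(T)$, so $T$ is a product of Weil restrictions of $\mathbb G_m$. Its $F$-irreducible factors give coordinates $\lambda_j$ on $X_F(T)\otimes\mathbb C$. The complement of $\Omega$ in $U=\{\Delta\ne0\}$ has codimension at least 2.

The Hessian of $\log f_0$ shows that $\det_W^2$ factors through $T$. We write $|\delta|$ for the positive character of $T(F)$ with $|\delta|\circ\chi=|\det_W|$.

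### 1.2 The result

The sets $\Omega(F)$ and $\Omega^*(F)$ consist of finitely many $G(F)$-orbits, denoted $O$ and $O^*$, all open. For Schwartz functions $\varphi,\varphi'$ and a quasi-character $\omega$ of $T(F)$, put
$$\hat\varphi(e,y)=\int\varphi(e,w)\psi(\langle w,y\rangle)\,dw,$$
$$Z_O(\varphi,\omega)=\int_O\varphi\cdot\omega(f)\,dx,\qquad Z^*_{O^*}(\varphi',\omega)=\int_{O^*}\varphi'\cdot\omega(f^*)\,dy .$$
On each family $\omega|\cdot|^\lambda$, $\lambda\in X_F(T)\otimes\mathbb C$, these integrals converge in a cone and continue meromorphically. They are rational when $F$ is $p$-adic.

**Theorem 1.2.1.** *There is an invertible matrix of meromorphic functions $\gamma_{O,O^*}(\omega)$, rational if $F$ is $p$-adic, such that for every $\varphi\in\mathcal S(V(F))$*
$$Z_O(\varphi,\omega)=\sum_{O^*}\gamma_{O,O^*}(\omega)\,Z^*_{O^*}(\hat\varphi,\omega|\delta|).$$

Fix a family of characters. For each $O^*$, choose $\varphi_{O^*}$ such that $\hat\varphi_{O^*}$ has compact support in $O^*$ and
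$$e_{O^*}(\omega)=Z^*_{O^*}(\hat\varphi_{O^*},\omega|\delta|)$$
is not identically zero. In the $p$-adic case, small support makes $e_{O^*}$ nowhere zero. The theorem asserts the vanishing of
$$R_O(\varphi,\omega)=Z_O(\varphi,\omega)-\sum_{O^*}\frac{Z_O(\varphi_{O^*},\omega)}{e_{O^*}(\omega)}\,Z^*_{O^*}(\hat\varphi,\omega|\delta|). \tag{2}$$
Invertibility then follows, because the $Z_O$ are linearly independent and $\sigma$ matches the two sets of orbits. Changing $\psi$ only rescales $W^\vee$, so its choice does not matter.

## 2. Passage to a number field

Until §4.2, $F$ is $p$-adic.

### 2.1 Two reductions

**Lemma 2.1.1.** *It suffices to treat spaces defined over a number field $K_0$ having $F$ as a completion.*

*Proof.* Choose a number field $k_0$, dense in $F$, over which $T$ is defined. All our data, including representatives of the orbits, are defined over a finitely generated extension $k_0(B)\subset F$. Here $B$ is a smooth $k_0$-variety, and the inclusion is a generic point $b_0\in B(F)$. After shrinking $B$, we obtain a family of regular spaces with constant torus $T$.

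By quantifier elimination [PR], a $k_0$-definable set is a Boolean combination of conditions "$g=0$" and "$g$ is an $N$-th power", with $g$ a polynomial over $k_0$. This has two consequences.

- A $k_0$-definable subset of $B(F)$ containing $b_0$ is a neighbourhood of $b_0$. So for $b$ near $b_0$, the chosen representatives still represent the distinct orbits $O_b$ and $O_b^*$.
- Off their zeros, finitely many polynomials $g_i(x,b)$ determine through their classes modulo $N$-th powers whether $x\in O_b$.

Take an embedded resolution of $\Delta\prod g_i$ on the generic fibre, and spread it out over $B$. Each point above $b_0$ has analytic coordinates $(u,b)$ in which the $g_i$, the components of $f$ and the Jacobian are units times monomials in $u$. On a small box, the integrand of $Z_{O_b}(\varphi,\omega)$ is therefore independent of $b$, for all $\omega$ in our family. By properness, finitely many disjoint boxes cover the inverse image of $\operatorname{supp}\varphi$ for $b$ near $b_0$.

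This proves the rationality of the zeta functions. It also shows that, for fixed $\varphi$, every term of (2) is constant in $b$ near $b_0$. Since $B$ is smooth, algebraic points are dense in $B(F)$. ∎

**Lemma 2.1.2.** *We may assume in addition that every geometric character of $G$ is trivial on $H_x^\circ$. Then $H_x^\circ$ is unimodular.*

*Proof.* Let $G'$ be generated by the derived group and the unipotent radical of $G$. Then $\ker\chi=G'H_x$. In the centre of a Levi subgroup, choose a torus $\tilde T$ mapping isogenously onto $T$, and put $G_1=G'\tilde T$.

We have $G=G_1H_x$. So $G_1$ has the same open orbits and relative invariants as $G$, and its connected stabilizers lie in $G'$.

The $G_1(F)$-orbits refine the $G(F)$-orbits. The theorem for $G_1$ thus expresses $Z_O$ through the finer dual orbits. Testing against $\hat\varphi$ supported in $\Omega^*(F)$ shows, by equivariance, that the coefficients are constant on $G(F)$-orbits.

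Unimodularity follows from $\operatorname{Lie}G/\operatorname{Lie}H_x\simeq V$. ∎

### 2.2 Separation of the orbits

Fix an orbit $O$ and a point $x_0\in O\cap\Omega(K_0)$. Put $H=H_{x_0}$ and $\pi=H/H^\circ$.

**Proposition 2.2.1.** *There is a finite extension $K/K_0$ with distinct finite places $v,v'$ such that $K_v=F$ and:*

1. *$T$ has the same rational characters over $K$ and over $F$;*
2. *$H^\circ$ has the same rational characters over $K$ and over $K_{v'}$;*
3. *if $x\in\Omega(K)$ lies in $G(K_w)x_0$ for all $w\ne v$, then $x\in O$.*

*Proof.* Choose a finite Galois extension $L/K_0$ which splits $T$ and the reductive quotient of $H^\circ$, and over which every component of $H$ has a point. Replace $K_0$ by a decomposition field at the given place $v_0$. Then $\Gamma=\operatorname{Gal}(L/K_0)$ is the decomposition group at $v_0$.

By Lang's theorem and Hensel's lemma, there is a finite set $\Sigma\not\ni v_0$ with the following property: $H(K')\to\pi(K')$ is onto for every finite extension $K'$ of a completion of $K_0$ at a place outside $\Sigma\cup\{v_0\}$.

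Let $d\ge2$ be a multiple of $|\Gamma|$. By weak approximation and Krasner's lemma, there is an extension $K/K_0$ of degree $d$ such that:

- $K\otimes_{K_0}F=F\times F'$, where $F'/F$ is unramified of degree $d-1$;
- every completion of $K$ above $\Sigma$ contains $L$.

Let $v,v'$ correspond to $F,F'$. Since $d-1$ is prime to $|\Gamma|$, the group $\operatorname{Gal}(LK/K)=\Gamma$ is the decomposition group at both places. This gives 1 and 2, and also $\pi(K_{v'})=\pi(K)$. Moreover $H(K_w)\to\pi(K_w)$ is onto for every $w\ne v,v'$.

For 3, let $\xi\in H^1(K,H)$ be the class of $x$. It is trivial at all $w\neq v$. Over $LK$, its image in $H^1(K,\pi)$ becomes a homomorphism that is trivial at almost all places, hence trivial by Chebotarev's theorem. So this image is inflated from $\Gamma$. It is trivial at $v'$, and therefore trivial.

Thus $\xi$ lifts to $\xi^\circ\in H^1(K,H^\circ)$. Over any field $K'\supset K$, the fibres of $H^1(K',H^\circ)\to H^1(K',H)$ are the orbits of $\pi(K')$ [Se, I.5.5]. Since $\pi(K_{v'})=\pi(K)$, we can choose $\xi^\circ$ trivial at $v'$. It is trivial at each $w\ne v,v'$ by the surjectivity above.

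Now use Kottwitz's theorems [Ko1, 1.2 and 2.6] for the reductive quotient of $H^\circ$, whose algebraic fundamental group we denote by $\pi_1$. They say that $H^1(F,H^\circ)$ is the torsion of the local Galois coinvariants of $\pi_1$, and that the local invariants of a global class have sum zero in the global coinvariants. Here both groups of coinvariants equal $(\pi_1)_\Gamma$. Hence $\xi^\circ$, and so $\xi$, is trivial at $v$. ∎

Let $k$ denote the rank of the group of $K$-rational characters of $H^\circ$.

### 2.3 The test function at $v'$

**Lemma 2.3.1.** *There are a character $\eta$ of $\mathcal O_{v'}^\times$ and a function $\Phi_{v'}\in\mathcal S(V(K_{v'}))$ such that:*

1. *$\Phi_{v'}$ is supported in $G(K_{v'})x_0$;*
2. *$\hat\Phi_{v'}$ is supported on points of $\Omega^*$ whose stabilizers are $G(K_{v'})$-conjugate to $H$;*
3. *$\int\Phi_{v'}\,\omega(f)\,dx\neq0$ whenever $\omega=\eta\circ\chi_0$ on the maximal compact subgroup of $T(K_{v'})$.*

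*Proof.* Let $\varpi$ be a uniformizer and $q$ the order of the residue field. For large $m$, put $\Lambda=\varpi^{2m}V(\mathcal O_{v'})$ and $a=\varpi^{-3m}$. Choose $\eta$ with $\eta(\exp t)=\psi(at)$ on a fixed small ideal, and set
$$\Phi_{v'}(x)=1_{x_0+\Lambda}(x)\,\eta\big(f_0(x)/f_0(x_0)\big)^{-1}.$$
Properties 1 and 3 are clear.

The quadratic remainder in $a\log(f_0(x)/f_0(x_0))$ is $O(q^{3m-4m})$. So $\Phi_{v'}$ is $1_{x_0+\Lambda}$ times $\psi(-a\langle d\log f_0(x_0),x-x_0\rangle)$.

Write $\sigma(x_0)=(e_0,y_0)$. On the support of $\hat\Phi_{v'}$ we then have $e-e_0=O(q^{-2m})$ and $y-ay_0=O(q^{2m})$. Hence $(e,y/a)$ lies in the open orbit of $\sigma(x_0)$. Scaling $W^\vee$ commutes with $G$, which gives 2. ∎

## 3. A regularized global integral

### 3.1 Notation

Let $\mathbb A$ be the adele ring of $K$. Everything in this section applies equally to $V^*$.

For $x\in\Omega(K)$, let $X_x$ be the Galois module of geometric characters of $H_x^\circ$, and $k_x$ the rank of its invariants. Put
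$$\rho_x=\lim_{s\to1}(s-1)^{k_x}L(s,X_x).$$
Give $G(\mathbb A)$ and $H_x^\circ(\mathbb A)$ their left Tamagawa measures, and let $\tau_x$ be the Tamagawa number of $H_x^\circ$.

At finite places put $\ell_{x,w}=L_w(1,X(G))/L_w(1,X_x)$, and put $\ell_{x,w}=1$ otherwise. Define
$$I_w(x,\Phi_w,\omega_w)=\ell_{x,w}\,[H_x(K_w):H_x^\circ(K_w)]\int_{G(K_w)x}\Phi_w(u)\,\omega_w(f(u))\,du .$$
This depends on $x$ only through its $G(K_w)$-orbit.

Let $\omega$ be a quasi-character of $T(\mathbb A)/T(K)$ and $\Phi=\otimes\Phi_w$. The definition of the Tamagawa measures gives, in case of absolute convergence,
$$\int_{G(\mathbb A)/H_x^\circ(\mathbb A)}\Phi(gx)\,\omega(\chi(g))\,|{\det}_Vg|\,dg=c\,\rho_x\prod_wI_w(x,\Phi_w,\omega_w), \tag{3}$$
where $c>0$ does not depend on $x$.

### 3.2 A height

When $k_x>0$, the quotient $H_x^\circ(\mathbb A)/H_x^\circ(K)$ has infinite volume. We cannot discard such points, since $k$ may be positive.

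**Lemma 3.2.1.** *There is a continuous function $\mathrm{ht}:G(\mathbb A)/G(K)\to[1,\infty)$, the same for $V$ and $V^*$, such that the integrals*
$$m_z(x,g)=\int_{H_x^\circ(\mathbb A)/H_x^\circ(K)}\mathrm{ht}(gh)^{-z}\,dh\qquad(0<z\le1)$$
*have the following properties.*

1. *$z^{k_x}m_z(x,g)\le C\tau_x\prod_wb_w(g_wx)$, where*
$$b_w(u)=C_w\max(1,\|u\|_w,|\Delta(u)|_w^{-1})^N .$$
*The constants do not depend on $x,g,z$, and $C_w=1$ for almost all $w$.*
2. *$m_z(x,g)/m_z(x,1)\to1$ as $z\to0$.*
3. *$\liminf_{z\to0}z^{k_x}m_z(x,1)>0$.*

*Proof.* The variety $G/H^\circ$ is finite over $\Omega$, hence quasi-affine. By [BHM], every character of $H^\circ$ therefore has an eigenvector in some $G$-module. Let $(\alpha_i)$ be a basis of $X_{x_0}$. Choose a $G$-module $M$ over $K$ containing, over $\bar K$, eigenvectors $e_i^\pm$ of characters $\pm\alpha_i$.

Fix a basis of $M$. For $e\in M(K')$, with $K'/K$ finite, put $\|ge\|=\prod_{w'}\|ge\|_{w'}^{1/[K':K]}$, using sup norms. Define
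$$\mathrm{ht}(g)=\max\Big(1,\ \sup_{0\ne e\in M(\bar K)}\|ge\|^{-1}\Big).$$
The product formula gives $\mathrm{ht}(1)=1$. The ratio $\mathrm{ht}(ug)/\mathrm{ht}(g)$ is bounded above and below in terms of the adelic operator norms of $u^{\pm1}$. This gives finiteness, continuity and 2.

Let $\mathfrak a=H_x^\circ(\mathbb A)/H_x^\circ(\mathbb A)^1\simeq\mathbb R^{k_x}$. Lift $\mathfrak a$ to a split real torus in $H_x^\circ(\mathbb A)$. The logarithms of the operator norms are $O(1+|t|)$ at $t\in\mathfrak a$. Integrating $e^{-Cz|t|}$ gives 3.

For 1, choose $\gamma\in G(\bar K)$ with $\gamma x_0=x$, and let $t\in\mathfrak a$ be the image of $h$. Let $\bar\alpha_i$ be the Galois average of the character of $H_x^\circ$ corresponding to $\alpha_i$. Then
$$\|gh\gamma e_i^\pm\|=e^{\pm\langle\bar\alpha_i,t\rangle}\|g\gamma e_i^\pm\|.$$
Consequently, for some real numbers $c_i$ independent of $h$,
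$$\log\mathrm{ht}(gh)\ \ge\ |\langle\bar\alpha_i,t\rangle-c_i|-\tfrac12\log\|g\gamma(e_i^+\otimes e_i^-)\| .$$

The vector $e_i^+\otimes e_i^-$ is fixed by $H^\circ$, so it defines a morphism $G/H^\circ\to M\otimes M$. The coordinates of this morphism are integral over $\bar K[\Omega]=\bar K[V][1/\Delta]$. Hence the last norm is at most $\prod_wb_w(g_wx)$ for suitable $N$ and $C_w$.

Finally, Galois acts on $X_x$ through a group of bounded order. So a fixed multiple of each $\bar\alpha_i$ is a $K$-rational character, and $k_x$ of these multiples are independent. Thus
$$\int_{\mathfrak a}\exp\big(-z\max_i|\langle\bar\alpha_i,t\rangle-c_i|\big)\,dt\le Cz^{-k_x}$$
uniformly in $x$. This gives 1.

The same $M$ serves for $V^*$, because the stabilizers are the same. ∎

### 3.3 Summation over the rational orbits

**Proposition 3.3.1.** *There is $\kappa$, independent of $\Phi$, such that on the cone $\mathcal C=\{\lambda\text{ real}:\lambda_j>\kappa\text{ for all }j\}$*
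$$\sum_{x\in G(K)\backslash\Omega(K)}\tau_x\,\rho_x\prod_wI_w(x,|\Phi_w|b_w,|\cdot|_w^\lambda)<\infty .$$
*Moreover $I_w(x_0,1_{V(\mathcal O_w)},\omega_w)=1+O(q_w^{-2})$ for unramified $\omega_w$ with $|\omega_w|=|\cdot|_w^\lambda$, $\lambda\in\mathcal C$.*

*Proof.* The map $Y=G/H^\circ\to\Omega$ is a $\pi$-torsor. Its fibre over $x\in\Omega(K)$ has a class $\xi\in H^1(K,\pi)$. The points of class $\xi$ are the images of the $K$-points of the twist $Y_\xi$, a homogeneous space whose stabilizers are the groups $H_x^\circ$. The module $X_x$ depends only on $\xi$, so we write $X_\xi,\rho_\xi,\ell_{\xi,w}$.

*a) One class.* Let $y\in Y_\xi(K)$ have stabilizer $G_y$. The number of $G(K)$-orbits in $Y_\xi(K)\cap G(\mathbb A)y$ is at most the order of $\ker^1(K,G_y)$, the set of locally trivial classes. By Sansuc's formula [San, 10.1], completed by [Ko2] and the Hasse principle for simply connected groups,
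$$\tau(G_y)\,|\ker^1(K,G_y)|=|\operatorname{Pic}G_y| .$$
The formula passes from the reductive quotient to the unimodular group $G_y$. Its right side is bounded, since only finitely many Galois actions on $\pi_1(H^\circ)$ occur.

The class $\xi$ therefore contributes at most $C\rho_\xi\prod_wJ_w(\xi)$, where
$$J_w(\xi)=\ell_{\xi,w}\int_{Y_\xi(K_w)}|\Phi_w|\,b_w\,|f|_w^\lambda\,du .$$

*b) Local estimates.* By Zariski–Nagata purity, $Y$ extends to a $\pi$-torsor over $U$. Choose a finite set of places $\Sigma_1$, independent of $\xi$, outside which all these objects have good reduction, $C_w=1$ and $\Phi_w=1_{V(\mathcal O_w)}$. At places of $\Sigma_1$, $J_w(\xi)$ is bounded independently of $\xi$ once $\kappa>N$.

Let $w\notin\Sigma_1$ and $q=q_w$. We divide the points $u\in V(\mathcal O_w)$ into three sets.

- The points where $\Delta(u)$ is not a unit contribute $O(q^{N-\kappa})$.
- The points of $U(\mathcal O_w)-\Omega(\mathcal O_w)$ contribute $O(q^{-2})$, because of the codimension.
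- If $\xi$ is unramified at $w$, the points of $\Omega(\mathcal O_w)$ contribute $\ell_{\xi,w}|Y_\xi(\mathbb F_q)|q^{-\dim V}=1+O(q^{-2})$.

The last equality follows from Lang's theorem and the order formula
$$|A(\mathbb F_q)|\,q^{-\dim A}=L_w(1,X(A))^{-1}(1+O(q^{-2}))$$
for connected linear groups $A$.

The fibres of $Y$ over $U(\mathcal O_w)$ are unramified. So if $\xi$ is ramified at $w$, no point of the last two sets lifts to $Y_\xi(K_w)$. For $\kappa\ge N+2$ we obtain
$$J_w(\xi)\le\begin{cases}1+Cq^{-2}&\text{if }\xi\text{ is unramified at }w,\\ Cq^{N-\kappa}&\text{otherwise.}\end{cases}$$
The same division proves the last assertion of the proposition, since $G(\mathcal O_w)$ is transitive on $Y(\mathcal O_w)$.

*c) All classes.* Let $D(\xi)$ be the product of the $q_w$ over the places $w\notin\Sigma_1$ where $\xi$ ramifies. Then $\prod_wJ_w(\xi)\ll D(\xi)^{N+1-\kappa}$.

The class $\xi$ and the module $X_\xi$ split over a Galois extension of bounded degree whose discriminant is $O(D(\xi)^{A_1})$. The number of fields of bounded degree grows polynomially with the discriminant [Sch], and each field splits boundedly many classes. So the number of $\xi$ with $D(\xi)\le t$ is $O(t^{A_2})$.

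By Artin induction, a power of $\rho_\xi$ is a monomial, with bounded exponents, in residues of Dedekind zeta functions of subfields of this extension. In bounded degree, such residues are bounded above and below by fixed powers of the discriminant. Thus $\rho_\xi\ll D(\xi)^{A_3}$.

The exponents $A_i$ do not depend on $\Sigma_1$. The sum converges for $\kappa>N+1+A_2+A_3$. ∎

## 4. Proof of the theorem

### 4.1 The $p$-adic case

Fix the family of characters of $T(F)$, and keep the data of §§2.2 and 2.3.

The product of the maximal compact subgroups of $T(K_v)$ and $T(K_{v'})$ embeds in $T(\mathbb A)/T(K)$. So there is a unitary character $\omega^0$ of this quotient which agrees with our family on the first factor and with $\eta\circ\chi_0$ on the second. Put $\omega=\omega^0|\cdot|^\lambda$. By Proposition 2.2.1(1), $\omega_v$ runs through the whole family.

Let $\Phi=\otimes\Phi_w$, where $\Phi_v=\varphi$ is arbitrary and $\Phi_{v'}$ is the function of Lemma 2.3.1. Set
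$$\theta_\Phi(g)=\sum_{x\in V(K)}\Phi(gx),$$
$$\mathcal Z_z(\varphi,\lambda)=z^k\int_{G(\mathbb A)/G(K)}\theta_\Phi(g)\,\omega(\chi(g))\,|{\det}_Vg|\,\mathrm{ht}(g)^{-z}\,dg .$$

**a) Unfolding.** By Lemma 2.3.1 and Proposition 2.2.1(2), only points $x\in\Omega(K)$ with $k_x\le k$ occur in $\theta_\Phi$. The same holds for $\theta_{\hat\Phi}$ on $V^*$.

Formally, $\mathcal Z_z$ is the sum over $G(K)\backslash\Omega(K)$ of the integrals (3), with the extra factor
$$z^km_z(x,g)\,/\,[H_x(K):H_x^\circ(K)]$$
inserted. Lemma 3.2.1(1) and Proposition 3.3.1 justify this for $\operatorname{Re}\lambda\in\mathcal C$, and bound the integral of the absolute value uniformly in $z$.

By a diagonal argument, choose $z_i\to0$ such that $z_i^km_{z_i}(x,1)$ converges for every rational point $x$ of $\Omega$ or $\Omega^*$ with $k_x\le k$. The limit is unchanged when $1$ is replaced by $g$, and it is positive for $x_0$, by Lemma 3.2.1. Dominated convergence gives, for $\operatorname{Re}\lambda\in\mathcal C$,
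$$\lim_i\mathcal Z_{z_i}(\varphi,\lambda)=\sum_x\mu(x)\prod_{w\ne v}I_w(x,\Phi_w,\omega_w)\cdot Z_{G(F)x}(\varphi,\omega_v). \tag{4}$$
Here the $\mu(x)\ge0$ depend on neither $\Phi$ nor $\lambda$, and $\mu(x_0)>0$.

**b) Poisson's formula.** Summation along $W$ gives
$$|{\det}_Vg|\,\theta_\Phi(g)=|\delta|(\chi(g))\,|{\det}_{V^*}g|\,\theta_{\hat\Phi}(g).$$
Apply a) to $V^*$. For $\operatorname{Re}\lambda$ in a non-empty open convex set $\mathcal C^*$, we get the same uniform bound, and
$$\lim_i\mathcal Z_{z_i}(\varphi,\lambda)=\sum_{O^*}c_{O^*}(\lambda)\,Z^*_{O^*}(\hat\varphi,\omega_v|\delta|), \tag{5}$$
with $c_{O^*}$ independent of $\varphi$.

By Hölder's inequality, the $\mathcal Z_z$ are holomorphic and locally uniformly bounded on the tube over the convex hull of $\mathcal C\cup\mathcal C^*$. By Vitali's theorem, $\mathcal Z_{z_i}$ converges on this connected tube to a holomorphic function $\mathcal Z(\varphi,\lambda)$.

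Substituting $\varphi=\varphi_{O^*}$ in (5) identifies $c_{O^*}$. Hence
$$\mathcal Z(\varphi,\lambda)=\sum_{O^*}\frac{\mathcal Z(\varphi_{O^*},\lambda)}{e_{O^*}(\omega_v)}\,Z^*_{O^*}(\hat\varphi,\omega_v|\delta|)$$
over $\mathcal C^*$, and then on the whole tube. Return to $\mathcal C$ and insert (4) on both sides. Away from the poles of the $Z^*_{O^*}$, this gives
$$\sum_x\mu(x)\prod_{w\neq v}I_w(x,\Phi_w,\omega_w)\cdot R_{G(F)x}(\varphi,\omega_v)=0. \tag{6}$$

**c) Isolating $O$.** Fix a real $\lambda\in\mathcal C$ away from these poles. Write $I_w^0(x)=I_w(x,1_{V(\mathcal O_w)},\omega_w)$. Choose a finite set $\Sigma_0$ containing $v$, $v'$, the archimedean places and the ramified places of $\omega^0$. By Proposition 3.3.1, we can take it so large that
$$\prod_{w\notin\Sigma_0}I_w^0(x_0)\ne0 .$$

Let $\Sigma\supset\Sigma_0$ be finite. For $w\notin\Sigma$, take $\Phi_w=1_{V(\mathcal O_w)}$. For $w\in\Sigma-\{v,v'\}$, take $\Phi_w$ to be $\omega_w^0(f)^{-1}$ times a non-zero, non-negative test function with compact support in $G(K_w)x_0$. Then $I_w(x_0,\Phi_w,\omega_w)\ne0$ for all $w\in\Sigma-\{v\}$.

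Let $A_\Sigma$ be the set of rational orbits lying in $G(K_w)x_0$ for all $w\in\Sigma-\{v\}$. Only these occur in (6), and at these places their local factors are those of $x_0$. Divide (6) by those factors and multiply by $\prod_{w\in\Sigma-\Sigma_0}I_w^0(x_0)$. We obtain
$$\sum_{x\in A_\Sigma}\mu(x)\prod_{w\notin\Sigma_0}I^0_w(x)\cdot R_{G(F)x}(\varphi,\omega_v)=0 .$$

These are subseries of the absolutely convergent series for $\Sigma=\Sigma_0$. Let $\Sigma$ increase to the set of all places. The remaining orbits are locally equivalent to $x_0$ at every $w\ne v$, so they lie in $O$ by Proposition 2.2.1(3). Therefore
$$\Big(\sum_{x\in\bigcap A_\Sigma}\mu(x)\Big)\prod_{w\notin\Sigma_0}I_w^0(x_0)\cdot R_O(\varphi,\omega_v)=0 .$$
The sum is at least $\mu(x_0)>0$, and the product is non-zero.

Thus the rational function $R_O(\varphi,\cdot)$ vanishes on a non-empty open set of real $\lambda$. It vanishes identically. ∎

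### 4.2 The archimedean case

Here the theorem is known when $\Omega=U$. The familiar argument with simple $D$-modules (compare [Gy]) gives the general case. By restriction of scalars, we may take $F=\mathbb R$.

Locally, $\omega(f)$ is a constant times a branch $f^s$ of a product of powers of the complex factors of $\Delta$. Let $D$ be the Weyl algebra of $V$, and $M_s=\mathbb C[V][1/\Delta]f^s$.

By [Sab], there is a Bernstein polynomial in $s$ that is a product of affine forms with non-negative slopes. Exclude from our family of characters the countably many proper hypersurfaces given by integer translates of these forms and of the poles of the zeta functions, for both $V$ and $V^*$.

Every $\Delta^mf^s$ then generates $M_s$. Since $M_s$ is a connection of rank one on $U$, it is simple. So $I=\operatorname{Ann}_Df^s$ is a maximal left ideal.

Removing $U-\Omega$ disconnects no component of $U(\mathbb R)$. Hence $O$ is a union of such components, up to a null set. By analytic continuation from large exponents, $I$ annihilates the distribution $u=Z_O(\cdot,\omega)$. Likewise, a maximal left ideal $I^*$, containing no non-zero polynomial, annihilates all the $u_{O^*}=Z^*_{O^*}(\cdot,\omega|\delta|)$.

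The distribution $\hat u:\hat\varphi\mapsto u(\varphi)$ is annihilated by the Fourier transform $\hat I$ of $I$. By equivariance it equals $\sum\gamma_{O^*}u_{O^*}$ on $\Omega^*(\mathbb R)$. Fix a non-zero polynomial $p$ vanishing on $V^*-\Omega^*$.

Suppose that some $\gamma_{O^*}\ne0$. Then $\hat I\subset I^*$, so $\hat I=I^*$. The difference $\hat u-\sum\gamma_{O^*}u_{O^*}$ is annihilated by $I^*$. It is tempered and supported in $\{p=0\}$, so it is also annihilated by a power of $p$. By the maximality of $I^*$, it is zero.

Suppose instead that all the $\gamma_{O^*}$ vanish. Then $p^N\hat u=0$ for some $N$. We claim that on a line $\omega|\chi_0|^t$ this happens for at most countably many $t$.

Otherwise one $N$ would work for infinitely many $t$. Apply the differential operator corresponding to $p^N$ to $\omega(f)|f_0|^t$, and divide by that function. The result is a polynomial in $t$. Its leading coefficient is a non-zero multiple of $p_{\rm top}(\sigma(x))^N$, where $p_{\rm top}$ is the part of highest degree in $W^\vee$. This is non-zero because $\sigma$ is dominant, a contradiction.

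So $R_O(\varphi,\omega)=0$ for a dense set of $\omega$, and hence for all $\omega$. ∎

## 5. Applications

### 5.1 Spaces of parabolic type

Let $\mathfrak g=\bigoplus\mathfrak g_i$ be a semisimple Lie algebra over $F$, graded by $H_0$. Suppose that $2H_0$ belongs to an $sl_2$-triple whose other members lie in $\mathfrak g_{\pm1}$. Let $G$ be the centralizer of $H_0$ in the adjoint group.

**Corollary 5.1.1.** *Let $P$ be any connected algebraic $F$-subgroup of $G$ with an open orbit in $\mathfrak g_1$. Then the zeta functions of $(P,\mathfrak g_1)$ and $(P,\mathfrak g_{-1})$ satisfy the functional equation of Theorem 1.2.1.*

*Proof.* The generic stabilizer in $G$ centralizes an $sl_2$-triple and is reductive. Hence $(G,\mathfrak g_1)$ is regular over $F$ [Ki, Chapter 2]. Its invariant $f_0$ is also a relative invariant of $P$. ∎

**Remark 5.1.2.** The hypotheses of the earlier theorems fail in this generality, even for parabolic $P$, as two elementary examples show.

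1. Grade $\mathfrak{sl}_8$ by four blocks of size 2. Then $\mathfrak g_1$ consists of triples of maps $x_i:V_i\to V_{i+1}$ between planes. Let $P$ fix lines $\ell_2\subset V_2$ and $\ell_3\subset V_3$. It has an open orbit. When $x_2$ is invertible and $x_1,x_3$ have rank one, the cross-ratio of
$$\operatorname{im}x_1,\quad \ell_2,\quad x_2^{-1}\ell_3,\quad x_2^{-1}\ker x_3$$
is $P$-invariant. So there are infinitely many singular orbits.

2. Take the short grading of $\mathfrak{so}_{m+2}$, $m\ge5$, so that $\mathfrak g_1$ is a quadratic space. Let $P$ stabilize an isotropic plane $\Pi$. The quadratic form is the only basic invariant. The non-isotropic vectors of $\Pi^\perp$ are singular, yet every relative character is trivial on their stabilizers.

### 5.2 The coefficients for very ramified characters

Let $F$ be $p$-adic and $E=0$. Put $n=\dim V$ and $d=\deg f_0$, and use dual coordinates and self-dual measures. Define a cocharacter $\varepsilon$ of $T$ by $f(tx)=\varepsilon(t)f(x)$.

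Let $Q_x$ be half the Hessian form of $\log f_0$ at $x$, and let $\gamma_\psi$ denote Weil's index. By equivariance, there is a constant $c_0$ with
$$|\det d^2\log f_0(x)|^{-1/2}=c_0\,|\delta|(f(x)).$$

**Proposition 5.2.1.** *Fix $\omega_1$ up to unramified twist. Let $\eta$ be a character of $F^\times$ of sufficiently large conductor, with $\eta(\exp t)=\psi(at)$ on a fixed small ideal. Put $\omega=\omega_1\cdot(\eta\circ\chi_0)$. Then for $x\in O$,*
$$\gamma_{O,O^*}(\omega)=\begin{cases}c_0\,|a|^{n/2}\,\omega(\varepsilon(a))\,\psi(-ad)\,\gamma_\psi(aQ_x)&\text{if }O^*=a\,\sigma(O),\\0&\text{otherwise.}\end{cases}$$

*Proof.* This is the usual stationary phase computation; [CH] gives its analogue over finite rings at good primes.

For each orbit fix a point $x$, and put $y=a\sigma(x)$. Let $\Lambda$ be a ball of radius about $|a|^{-2/5}$, and take
$$\varphi(u)=1_{x+\Lambda}(u)\,\psi(-\langle u,y\rangle).$$
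On $x+\Lambda$ the cubic part of $a\log f_0$ is negligible, while $|a|\operatorname{radius}(\Lambda)^2\to\infty$. Weil's formula for Gaussian integrals gives
$$Z_O(\varphi,\omega)=\omega(f(x))\,\psi(-ad)\,\gamma_\psi(aQ_x)\,|a|^{-n/2}\,c_0\,|\delta|(f(x)).$$
The zeta integrals of $\varphi$ over the other orbits vanish.

We have $\hat\varphi(y')=\operatorname{vol}(\Lambda)\,\psi(\langle x,y'-y\rangle)\,1_{y+\Lambda^\perp}(y')$. On this support, the quadratic part of $a\log(\chi_0\circ f^*)$ is negligible. By (1), its linear part cancels the phase of $\hat\varphi$. So only the orbit of $y$ contributes, with value
$$(\omega|\delta|)(f^*(y))=(\omega|\delta|)(f(x))\,\omega(\varepsilon(a))^{-1}|a|^{-n}.$$
Dividing gives the formula. As $x$ runs through representatives of the orbits, so does $y$ on the dual side. ∎

When there is a single absolutely irreducible basic invariant, this determines the matrix for all but finitely many families of characters.
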